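\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\cX}{\mathcal X}

\title{Local equilibrium at the free boundary of\\ branching Brownian motions with selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ Brownian particles which branch at rate one. At each branching the leftmost particle ($N$-BBM) or the particle farthest from the origin (Brownian bees in $\R^d$) is removed. We prove that, seen from the extreme particle on the space scale $N^{-1/2}$ and the time scale $N^{-1}$, the system converges to a stationary process of infinitely many particles. The limit is the same for both models, in every dimension, at every positive time and in the stationary state. It differs from the limit of independent particles sampled from the hydrodynamic profile.
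\end{abstract}

\noindent{\small {\it MSC:} 60K35, 82C22, 35R35.\quad
{\it Keywords:} local equilibrium, branching and selection, free boundaries.}

\section{Introduction}

We consider a population of $N$ Brownian particles which branch at rate one. Whenever a particle branches, the least fit particle is removed. In the $N$-BBM the particles live in $\R$ and the least fit is the leftmost one. This is the continuous time version, \cite{Mai}, of the models of Brunet and Derrida, \cite{BD}. In the Brownian bees model, \cite{BBNP}, the particles live in $\R^d$ and the least fit is the one farthest from the origin.

On the macroscopic scale both models are well understood. The empirical measure converges to the solution of a free boundary problem, \cite{DFPS,BBP,BBNP,BBNP1}. In the stationary state it converges to the minimal travelling wave for the $N$-BBM, \cite{BT}, and to a Dirichlet eigenfunction for the bees, \cite{BBNP}.

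The empirical measure, however, does not see the particles on which selection acts. The limiting density vanishes linearly at the free boundary, so the extreme particles should be at distances of order $N^{-1/2}$ from each other. They then exchange their order in times of order $N^{-1}$, which is also the time between two removals. In this layer diffusion and selection have the same strength. Our aim is to find the law of the particles in the layer, that is, to prove local equilibrium at the free boundary. The layer appears in the physics literature, \cite{SSM}, as the smallest scale contributing to the fluctuations of the swarm radius. As far as we know, no limit law for it has been obtained in either model.

We prove that the layer is described by a single process with no parameters: infinitely many independent Brownian particles, the $k$-th of which is near $\sqrt k$, with the leftmost one removed at rate one. We show that this process, seen from its leftmost particle, has a unique equilibrium, and that both models converge to it.

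The closest results concern the infinite Atlas model, where the leftmost particle is pushed instead of removed. There the gaps have explicit product invariant measures, \cite{PP}, and convergence to equilibrium is proved with their help, \cite{DJO,BB}. Here no formula for the invariant measure is available. Moreover the position of the boundary is expected to fluctuate by more than the width of the layer, \cite{SSM}, and we have to show that these fluctuations only translate the layer.

\section{Model and Results}\label{sec2}

{\bf The particle systems.} The particles move as independent standard Brownian motions. At the times of a Poisson process of rate $N$ a uniformly chosen particle is duplicated, and then a particle of lowest score is removed. The score of a particle at $x$ is $x$ for the $N$-BBM, where $x\in\R$, and $-|x|$ for the Brownian bees, where $x\in\R^d$, $d\ge1$. We write $x^N_1(t)\le\dots\le x^N_N(t)$ for the ordered scores. (In \cite{BBP,BBNP,BBNP1} the generator is $\Delta$ instead of $\frac12\Delta$. We quote their results after rescaling space.)

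{\bf The initial condition.} We assume one of the following.
\begin{itemize}
\item[(i)] The $N$-BBM starts from independent particles with a common bounded density, whose support is bounded on the left.
\item[(ii)] The bees start from independent particles with an arbitrary common law on $\R^d$.
\item[(iii)] The $N$-BBM seen from its leftmost particle, or the bees, start from the invariant measure. It exists and is unique by \cite[Theorem 1.1]{BT} and, for large $N$, by \cite[Theorem 1.2]{BBNP}.
\end{itemize}
These assumptions are used only to quote a law of large numbers for the empirical measure.

{\bf The edge process.} Let
\[
\cX=\{x_1\le x_2\le\dots:\ x_k/\sqrt k\to1\},\qquad \cX_0=\{x\in\cX:x_1=0\}.
\]

\begin{definition}
The edge process starts from a configuration which is finite or belongs to $\cX$. The particles move as independent standard Brownian motions on $\R$. At the rings of an independent Poisson clock of rate one the leftmost particle, if there is any, is removed. We denote the ordered positions by $X_k(t)$, the positions seen from the leftmost particle by $Y_k=X_k-X_1$, and the gaps by $Z_k=X_{k+1}-X_k$.
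\end{definition}

In a bounded time interval the particle starting at $x_k$ moves almost surely by $O(\sqrt{\log k})$, and finitely many particles are removed. Hence the process is well defined and preserves $\cX$.

Let $\Pi$ be the Poisson point process of intensity $2x\,dx$ on $(0,\infty)$. If $N$ independent points are sampled from the minimal travelling wave $2xe^{-\sqrt2x}$ and multiplied by $\sqrt N$, they converge to $\Pi$. Thus $\Pi$ is what propagation of chaos would predict for the layer. The following two theorems show that the layer has a universal law and that this prediction is wrong.

\begin{thm}\label{teo1}
There is a probability $\pi$ on $\cX_0$ with the following properties.
\begin{itemize}
\item[(a)] For every initial configuration in $\cX$ and every $k$, the law of $(Y_1(t),\dots,Y_k(t))$ converges in total variation, as $t\to\infty$, to the corresponding marginal of $\pi$.
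\item[(b)] $\pi$ is the unique invariant probability of the process $Y$ on $\cX_0$.
\item[(c)] $\pi$ is not the law of $\Pi$ seen from its leftmost point.
\end{itemize}
\end{thm}

\begin{thm}\label{teo2}
Assume (i), (ii) or (iii). For every $t>0$, $k\ge1$ and $S\ge0$ the law of
\[
\Big(\sqrt N\,\big[x^N_j(t+s/N)-x^N_1(t)\big]:\ j\le k,\ s\in[0,S]\Big)
\]
converges in total variation, as $N\to\infty$, to the law of $(X_j(s):j\le k,\ s\in[0,S])$ for the edge process with initial law $\pi$.
\end{thm}

Both theorems follow from a criterion, Theorem \ref{crit}. It says that if the counting function of the particles is close to a parabola on one large scale $R$, then after a time $R^2$ the edge is close to equilibrium.

The proof of the criterion has two parts. In the first we show that closeness to a parabola improves when the scale is reduced. In Section \ref{sec3} we bound the counting function by moving all the removals of a short time interval to its beginning or to its end. This is the method of barriers of \cite{DFP,CDGP,DF}, applied to the $N$-BBM in \cite{DFPS}. We need it at every scale between the macroscopic and the microscopic one. In Section \ref{sec4} we prove that the barriers get closer to a translated parabola. The argument is an improvement of flatness, as in the regularity theory of free boundaries, see for instance \cite{DS}.

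In the second part, Section \ref{sec5}, we differentiate the law of the gaps with respect to the initial positions. By an exchange of paths as in \cite{KM}, a gap contributes to the derivative only when its two particles have never met. The first part allows us to bound this probability through the exit time of a planar Brownian motion from a wedge. A related formula for the derivative is used for Atlas models in \cite{BaBr}. Rigidity estimates followed by an interpolation between initial data are also the route to edge universality for Dyson Brownian motion, \cite{LY}.

Theorems \ref{teo1} and \ref{teo2} are deduced in Sections \ref{sec6} and \ref{sec7}.

\section{Microscopic inequalities}\label{sec3}

{\bf The setup.} Until Section \ref{sec7} we use microscopic units. We fix $C_0\ge2$. A \emph{system} is either the edge process, for which we set $N=\Lambda=\infty$, or the following process of $N$ particles. At the rings of a Poisson clock of rate one a uniformly chosen particle is duplicated and then the leftmost one is removed. Between rings the particles move as independent copies of a continuous strong Markov process $\xi$ on $\R$ or on a half line $(-\infty,z_0]$. We assume that, for some $\Lambda$ with $\Lambda\le\sqrt N\le C_0\Lambda$:
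\begin{itemize}
\item[(H1)] $P_z(\sup_{r\le s}|\xi_r-z|\ge y)\le C_0e^{-y^2/(C_0s)}$ for all $z$ and all $y,s>0$.
\item[(H2)] For $z\le4\Lambda$ the laws of $(\xi_r)_{r\le s}$ and of Brownian motion, both started at $z$, are at total variation distance at most $C_0\sqrt s/\Lambda$.
\end{itemize}
By coupling two copies when they meet, $P_z(\xi_s\le x)$ is non increasing in $z$. For the edge process $\xi$ is Brownian motion. The constants $C,c>0$ may depend on $C_0$, but not otherwise on the system.

We write $X_k(t)$ for the ordered positions and $F(x,t)$ for the number of particles in $(-\infty,x]$. With $B$ a standard Brownian motion, let
\[
\Phi(y)=y_+^2,\qquad\om(y)=\cosh(y_+),\qquad\|g\|=\sup_y\frac{|g(y)|}{\om(y)},\qquad G_sg(y)=Eg(y+B_s).
\]
Since $\Phi''\le2$ and $\om''\le\om$, we have
\begin{equation}\label{basic}
G_s\Phi\le\Phi+s,\qquad G_s\om\le e^{s/2}\om.
\end{equation}
Moreover $\Phi+1\le2\om$ and $\om(y+z)\le e^{|z|}\om(y)$.

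\begin{definition}
A configuration with counting function $F$ is \emph{$(\delta,R)$-flat at $a$} if
\[
\|R^{-2}F(a+R\,\cdot)-\Phi\|\le\delta .
\]
\end{definition}

If $F(a+R\,\cdot)\le5R^2\om$, then by summing over intervals of length $R$ we get, for each $c>0$,
\begin{equation}\label{sum}
\sum_k\exp\{-c(X_k-a-Ry)_+^2/R^2\}\le C(c)\,R^2\om(y),\qquad y\in\R.
\end{equation}

{\bf The barrier.} Given $\delta\in(0,\frac12)$ and $\sigma\in[\frac14,1]$ we set
\[
J=\lceil\delta^{-2}\rceil,\qquad\eps=\sigma/J\le\delta^2,\qquad G=G_\eps,\qquad Kg=(g-\eps)_+.
\]
The operator $K$ removes the leftmost mass $\eps$. Both $G$ and $K$ preserve order, and $|Kg-Kg'|\le|g-g'|$. For $0\le j\le J$ let
\[
f_j(y)=R^{-2}F(a+Ry,\,j\eps R^2),\qquad u_j=(KG)^jf_0 .
\]

\begin{thm}\label{micro}
Let $\delta$ be small enough and
\begin{equation}\label{adm}
\max\{1/R,\ R/\Lambda\}\le\delta^8,\qquad|a|\le\Lambda .
\end{equation}
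If the initial configuration is $(\delta,R)$-flat at $a$, then $\|f_J-u_J\|\le C\delta^2$ with probability at least $1-Ce^{-cR}$.
\end{thm}

Postponing the removals gives a lower bound on $F$ directly. Anticipating them gives an upper bound, which for two species of random walks is obtained by a coupling in \cite[Theorem 3.1]{DF}. We prove a version for exponential moments, which also takes care of the births.

\begin{lemma}\label{antic}
Fix $x\in\R$ and $\tau>0$, and condition on the clock having $m$ rings at given times in $(0,\tau)$. Let
\[
M=\sum_{k>m}P_{X_k(0)}(\xi_\tau\le x)+\frac{m^2}N .
\]
If $\beta>0$ and $\beta e^{2m/N}\le1$, then
\begin{equation}\label{expm}
E(1+\beta)^{F(x,\tau)}\le\exp\{\beta e^{2m/N}M\}.
\end{equation}
Moreover $EF(x,\tau)\le e^{2m/N}M$.
\end{lemma}

\begin{proof}
Let $\phi_s(z)=P_z(\xi_{\tau-s}\le x)$ and
\[
Q_s(j,\lambda)=\prod_{k>j}\big(1+\lambda\phi_s(X_k(s))\big).
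\]
As $\phi_s$ is non increasing, this is the infimum, over all the sets of at most $j$ particles, of the product over the particles outside the set. Between two rings each such product is a martingale. Hence $Q_s(j,\lambda)$ is a supermartingale there.

Consider a ring at time $s$, and let $1\le j\le m$. The duplication of a particle at $z$ multiplies $Q(j,\lambda)$ by at most $1+\lambda\phi_s(z)$. Removing the leftmost particle and replacing $j$ by $j-1$ does not change the product. The average of the factor over the choice of $z$ is at most
\[
e^{\lambda m/N}\prod_{k>j}e^{\lambda\phi_s(X_k(s-))/N}.
\]
If $\lambda'=\lambda e^{2/N}\le1$ and $\phi\in[0,1]$, then $\log(1+\lambda'\phi)-\log(1+\lambda\phi)\ge(\lambda'-\lambda)\phi/2\ge\lambda\phi/N$. Therefore the conditional mean of $Q_s(j-1,\lambda)$ is at most $e^{\lambda m/N}Q_{s-}(j,\lambda')$.

We now follow $Q_s(j,\beta e^{2j/N})$, where $j$ is the number of rings after time $s$. At time $\tau$ it equals $(1+\beta)^{F(x,\tau)}$, and \eqref{expm} follows. The bound on the mean is obtained by letting $\beta\to0$.
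\end{proof}

\noindent{\bf Proof of Theorem \ref{micro}.} We claim that if $f_j\le5\om$ then, with conditional probability at least $1-Ce^{-cR}$,
\begin{equation}\label{step}
KGf_j-C\delta^4\om\ \le\ f_{j+1}\ \le\ GKf_j+C\delta^4\om .
\end{equation}
Let $\tau=\eps R^2$, and let $X_k$ be the positions at the start of the step. By \eqref{adm}, except with probability $2e^{-cR}$ the number $m$ of rings in the step satisfies $|m-\eps R^2|\le\delta^4R^2$. We condition on such a realization of the clock. Then $m/N\le C\delta^4$ and $m^2/N\le C\delta^4R^2$.

{\it Replacing $\xi$ by Brownian motion.} Write $x=a+Ry$ and $D(z)=|P_z(\xi_\tau\le x)-P(z+B_\tau\le x)|$. We show that
\begin{equation}\label{kern}
\sum_kD(X_k)\le C\delta^4R^2\om(y).
\end{equation}
Suppose $y\le\Lambda/R$, so that $x\le2\Lambda$. Then $D(z)\le CR/\Lambda$, by (H2) if $z\le4\Lambda$ and by (H1) otherwise. Also $D(z)\le Ce^{-c(z-x)_+^2/R^2}$ by (H1). We take the geometric mean of the two bounds and use \eqref{sum} and \eqref{adm}. If instead $y>\Lambda/R$, the sum is at most $N\le C_0^2\Lambda^2\le CR^2(R/\Lambda)^{1/2}\om(y)$.

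{\it Upper bound at a point.} We have $\sum_{k>m}P(X_k+B_\tau\le x)=G_\tau(F-m)_+(x)$. Hence in Lemma \ref{antic}
\[
M\le R^2GKf_j(y)+C\delta^4R^2\om(y).
\]
We take $\beta=\delta^4$ and use $\log(1+\beta)\ge\beta(1-\beta)$ and $GKf_j\le C\om$. For $C'$ large, Markov's inequality gives
\[
F(x,(j+1)\tau)\le h^+(y):=R^2GKf_j(y)+C'\delta^4R^2\om(y),
\]
except with probability $\exp\{-\delta^8R^2\om(y)\}\le e^{-R\om(y)}$.

{\it Lower bound at a point.} Continue the paths of the particles $X_k$ after their removal, and let $F^0(x)$ be the number of these paths which end in $(-\infty,x]$. Then $F(x,(j+1)\tau)\ge(F^0(x)-m)_+$. The variable $F^0(x)$ is a sum of independent indicators. By \eqref{kern} its mean differs from $h^-(y):=R^2Gf_j(y)\le CR^2\om(y)$ by at most $C\delta^4R^2\om(y)$. By Chernoff's bound, for $C'$ large, $F^0(x)\ge h^-(y)-C'\delta^4R^2\om(y)$ except with probability $e^{-R\om(y)}$.

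{\it All points.} The functions $h^\pm$ are continuous, non decreasing and bounded by $CR^2\om$. For each positive integer $n$ in their range, we apply the upper bound at the largest solution of $h^+=n$ and the lower bound at the smallest solution of $h^-=n$. The total probability of failure is at most
\[
2\sum_{n\ge1}\exp\big\{-R\max(1,n/(CR^2))\big\}\le Ce^{-cR}.
\]
Counting functions are non decreasing, so the bounds extend to every $y$ with an additional error $1\le\delta^4R^2$. This proves \eqref{step}.

If \eqref{step} holds in the first $j$ steps, then by \eqref{basic}
\[
u_j-Cj\delta^4\om\le f_j\le(GK)^jf_0+Cj\delta^4\om,
\qquad\text{and}\qquad(GK)^jf_0\le Gu_{j-1}\le u_j+\eps .
\]
Thus $\|f_j-u_j\|\le C\delta^2$. Since $u_j\le G_{j\eps}f_0\le4\om$, we get $f_j\le5\om$ for small $\delta$ and the induction continues. There are $J\le2R$ steps. \qed

\section{Macroscopic inequalities}\label{sec4}

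This section is deterministic. We keep the notation $\sigma,J,\eps,G,K$ and $u_j=(KG)^jf_0$. The result is that near the origin $u_J$ is much closer to a translate of $\Phi$ than $f_0$ was to $\Phi$.

\begin{thm}\label{macro}
There is a constant $C_1$ such that the following holds for $\delta$ small enough. If $f_0\ge0$ is non decreasing and $\|f_0-\Phi\|\le\delta$, then
\begin{equation}\label{persist}
\|u_J-\Phi\|\le2\delta+\delta^2 .
\end{equation}
If moreover $\sigma\ge\frac34$, there is $h$ with $|h|\le C_1\delta$ such that
\begin{equation}\label{improve}
|u_J(y)-\Phi(y-h)|\le C_1\big(\delta^2+\delta\,y_+^3e^y\big),\qquad y\in\R .
\end{equation}
\end{thm}

\subsection{Bounds near the boundary}

Let $\Psi=K\Phi$. We first check that
\begin{equation}\label{sub}
G\Psi\ge\Psi+\eps\quad\text{on }[\sqrt\eps,\infty).
\end{equation}
Indeed $\Psi(y)=y^2-\eps+(\eps-y^2)\mathbf 1_{y<\sqrt\eps}$. With $p_\eps$ the density of $B_\eps$, for $z\ge0$ we get
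\[
(G\Psi-\Psi-\eps)(\sqrt\eps+z)=e^{-z^2/2\eps}\int_0^\infty(2\sqrt\eps s-s^2)\,e^{-sz/\eps}p_\eps(s)\,ds .
\]
The polynomial changes sign from positive to negative at $s=2\sqrt\eps$. So the integral does not increase if $e^{-sz/\eps}$ is replaced by its value at that point. What remains is a positive multiple of $\eps(\sqrt{2/\pi}-\frac12)>0$.

By \eqref{basic} and \eqref{sub}, $KG\Phi\le\Phi$ and $KG\Psi\ge\Psi$. Hence $\Psi-2\delta\om\le u_j\le\Phi+2\delta\om$, which proves \eqref{persist}.

\begin{lemma}\label{near}
If $\frac12\le j\eps\le\sigma$, then
\[
\Psi(y-36\delta)-4\delta(\om(y)-1)\le u_j(y)\le\Phi(y+36\delta)+4\delta(\om(y)-1).
\]
\end{lemma}

\begin{proof}
Let $e_j=2\delta e^{j\eps/2}(\om-1)+(2\delta-4\delta j\eps)_+$. Then $e_0=2\delta\om$ and $e_j\ge0$. By \eqref{basic}, $Ge_j\le e_{j+1}+6\delta\eps$ for $j<J$. Define
\[
v_j^+=(1-6\delta)\Phi(\cdot+36\delta)+e_j,\qquad v_j^-=(1+6\delta)\Psi(\cdot-36\delta)-e_j .
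\]
For $y\ge0$ we have $6y^2-36y\le y^4/24\le\cosh y$. This gives $v_0^-\le\Phi-\delta\om$ and $v_0^+\ge\Phi+\delta\om$ when $\delta\le1/12$.

By \eqref{basic}, $Gv_j^+-\eps\le v_{j+1}^+$. Since $v^+_{j+1}\ge0$, we get $KGv_j^+\le v_{j+1}^+$. Where $\Psi(\cdot-36\delta)>0$, \eqref{sub} gives $Gv_j^--\eps\ge v_{j+1}^-$, and elsewhere $v_{j+1}^-\le0$. Thus $KGv_j^-\ge v_{j+1}^-$. By induction $v_j^-\le u_j\le v_j^+$. Finally $e_j\le4\delta(\om-1)$ for $j\eps\ge\frac12$.
\end{proof}

\subsection{Comparison with the heat equation}

We prove \eqref{improve}. Let $j_0=\lceil1/(2\eps)\rceil$, $y_0=38\delta$, and consider $j_0\le j\le J$. By Lemma \ref{near}, $u_j(y_0)\ge3\delta^2-C\delta^3>0$. Since $u_j$ is non decreasing, $u_{j+1}=Gu_j-\eps$ on $[y_0,\infty)$ for $j<J$.

Set $w_j=u_j-\Phi$ and $w_j'=u_j-\Psi$, so that $0\le w_j'-w_j\le\delta^2$. By \eqref{basic} and \eqref{sub},
\begin{equation}\label{subsup}
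w_{j+1}\le Gw_j,\qquad w'_{j+1}\ge Gw'_j\qquad\text{on }[y_0,\infty).
\end{equation}
Lemma \ref{near} also gives
\begin{equation}\label{wbound}
|w_j(y)|\le C\delta^2+C\delta\sinh(y_+).
\end{equation}

Let $q$ be the odd function equal to $w_{j_0}$ on $(0,\infty)$, and let $q_j=G_{(j-j_0)\eps}\,q$. On the positive half line this is the evolution of $q$ under Brownian motion killed at $0$, for which $\sinh$ is an eigenfunction. Hence $|q_j(y)|\le C\delta^2+C\delta\sinh|y|$.

Take $y\ge y_0$ and $W=y+B_\eps$. Conditionally on $W<0$, the density of $|W|$ is proportional to $e^{-sy/\eps}p_\eps(s)$, so $|W|$ is stochastically smaller than $|B_\eps|$. It follows that $E[\sinh|W|;W<y_0]\le C\delta P(W<y_0)$. Therefore, for a constant $C_2$,
\[
E\big[|w_j-q_j|(W)+|w_j'-q_j|(W);\,W<y_0\big]\le C_2\delta^2P(W<y_0).
\]
Together with \eqref{subsup}, this shows by induction on $j\ge j_0$ that $w_j-q_j\le C_2\delta^2$ and $w_j'-q_j\ge-C_2\delta^2$ on $[y_0,\infty)$. On $[0,y_0]$ both $w_j$ and $q_j$ are $O(\delta^2)$. Thus
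\[
|u_J(y)-y^2-q_J(y)|\le C\delta^2,\qquad y\ge0 .
\]

Now $q_J=G_sq$ with $s\in[\frac18,1]$ and $|q(y)|\le C\delta e^{|y|}$. So the first three derivatives of $q_J$ are bounded by $C\delta e^{|y|}$. Put $h=-q_J'(0)/2$. As $q_J$ is odd, $|q_J(y)+2hy|\le C\delta y^3e^y$ for $y\ge0$. Also $|\Phi(y-h)-y^2+2hy|\le h^2$ for $y\ge0$, and \eqref{improve} follows there. For $y<0$ both $u_J(y)$ and $\Phi(y-h)$ are $O(\delta^2)$, by \eqref{wbound}. Theorem \ref{macro} is proved. \qed

\section{From flatness to local equilibrium}\label{sec5}

In this section we prove the following criterion. For a function $g$ on $\R^k$ we write $g(Z)=g(Z_1,\dots,Z_k)$. An observable is set equal to $0$ when there are too few particles to define it.

\begin{thm}\label{crit}
There is a probability $\pi$ on $\cX_0$, invariant for the process $Y$, and for each $C_0$ there are $\delta_0,\gamma>0$, such that the following holds.
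\begin{itemize}
\item[(a)] Let $g$ be bounded, with bounded continuous first derivatives. If a system starts from a configuration which is $(\delta_0,R)$-flat at $0$, and $R\le\delta_0^8\Lambda$, then
\[
|Eg(Z(R^2))-E_\pi g(Z)|\le C(g)\,R^{-\gamma/10}.
\]
\item[(b)] Consider a sequence of systems and of scales $R\to\infty$, with $R\le\delta_0^8\Lambda$. Suppose that the initial configuration is $(\delta_0/2,R)$-flat at $0$ with probability tending to one. Then, for all $k$ and $S$, the law of $(X_j(R^2+s)-X_1(R^2))_{j\le k,\,0\le s\le S}$ converges in total variation to the law of $(X_j(s))_{j\le k,\,0\le s\le S}$ for the edge process started from $\pi$.
\end{itemize}
\end{thm}

In Subsection \ref{s51} we carry flatness from the scale $R$ to a much smaller scale $\rho$. In Subsection \ref{s52} we show that on this scale any system can be replaced by a finite edge process. In Subsection \ref{s53} we prove that the gaps of the latter forget the initial condition. The theorem is deduced in Subsection \ref{s54}.

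\subsection{Rigidity}\label{s51}

\begin{prop}\label{onestep}
There are $\theta_0\in(0,2^{-8}]$ and $\delta_0>0$ with the following property. Let $\delta\le\delta_0$, assume \eqref{adm}, and let the initial configuration be $(\delta,R)$-flat at $a$.
\begin{itemize}
\item[(a)] If $\sigma\in[\frac14,1]$, then with probability at least $1-Ce^{-cR}$ the configuration at time $\sigma R^2$ is $(3\delta,R)$-flat at $a$.
\item[(b)] If $\sigma\in[\frac34,1]$ and $\theta\in[\theta_0^2,\theta_0]$, then with probability at least $1-Ce^{-cR}$ it is $(\delta/2,\theta R)$-flat at a point $a'$ with $|a'-a|\le C_1\delta R$.
\item[(c)] If $\sigma\in[\frac12,1]$, then
$P\big(X_1(\sigma R^2)\le a-\sqrt\delta R\log R\big)\le Ce^{-c(\log R)^2}+CR^4/N$.
\end{itemize}
\end{prop}

\begin{proof}
Statement (a) follows from Theorem \ref{micro} and \eqref{persist}. For (b) take $a'=a+Rh$ and write $y=h+\theta z$. Then $y_+^3e^y\le C(\delta^3+\theta^3)\om(z)$ and $\om(y)\le C\om(z)$. By Theorem \ref{micro} and \eqref{improve},
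\[
\|\theta^{-2}f_J(h+\theta\,\cdot)-\Phi\|\le C\theta\delta+C\theta^{-2}\delta^2 .
\]
This is at most $\delta/2$ if we choose first $\theta_0$ and then $\delta_0$ small.

For (c) let $\tau=6\delta R^2\le R^2/4$. By (a) we may assume that the configuration at time $\sigma R^2-\tau$ is $(3\delta,R)$-flat at $a$. It then has at most $\tau/2$ particles in $(-\infty,a]$. Except with probability $Ce^{-cR}$, the number $m$ of rings in the remaining time is between $\tau/2$ and $2\tau$, and then $X_k>a$ for $k>m$. We apply Lemma \ref{antic} with $x=a-\sqrt\delta R\log R$. By (H1) and \eqref{sum}, $M\le CR^2e^{-c(\log R)^2}+R^4/N$. The claim follows from the bound on the mean of $F$.
\end{proof}

Define $\alpha\le1/16$ by $\theta_0^{2\alpha}=\frac12$, and set $\gamma=\alpha/4$. From now on $\rho$ is a large parameter and
\[
\ell=\rho(\log\rho)^{3/4},\qquad n_\rho=\lfloor\ell^2\rfloor .
\]
A probability is called \emph{negligible} if it is $O(\rho^{-p})$ for every $p$.

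\begin{definition}
A configuration is \emph{$\rho$-good at $a$} if it is $(1,\rho)$-flat at $a$ and its particles can be numbered in such a way that
\[
|x_k-a-\sqrt k|\le\rho^{1-\gamma}\ \text{ for }k\le n_\rho,\qquad x_k\ge a+\tfrac34\ell\ \text{ for }k>n_\rho .
\]
We call the first $n_\rho$ particles \emph{inner} and the others \emph{outer}.
\end{definition}

\begin{prop}\label{rigid}
Let the initial configuration be $(\delta_0,R)$-flat at $0$, with $\rho^{10}\le R\le\delta_0^8\Lambda$. Let $t=R^2-\rho^2$ or $t=R^2$. With probability at least $1-C\rho^{-6}$ the configuration at time $t$, numbered from the left, is $\rho$-good at a point $a$ with $|a|\le\Lambda$.
\end{prop}

\begin{proof}
Choose an integer $I$ and $\theta\in[\theta_0^2,\theta_0]$ with $\rho=\theta^IR$. Let $R_i=\theta^iR$ and $\delta_i=\max\{2^{-i}\delta_0,R_i^{-1/8}\}$. Since $\theta\le2^{-8}$, each pair $(\delta_i,R_i)$ satisfies the first condition in \eqref{adm}. Moreover $\delta_i\le\delta_0$ and $\delta_i/2\le\delta_{i+1}$.

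We apply Proposition \ref{onestep}(b) repeatedly with $\sigma=1-\theta^2$. Except with probability $\sum_iCe^{-cR_i}\le Ce^{-c\rho}$, for each $i<I$ the configuration at time $R^2-R_i^2$ is $(\delta_i,R_i)$-flat at a point $a_i$. Here $|a_i|\le2C_1\delta_0R\le\Lambda$, as required.

We have $2^{-I}\le(\rho/R)^\alpha\le\rho^{-9\alpha}$, so $\delta_{I-1}\le\rho^{-\alpha}$. In the last step we use (b) and (c), with $\sigma=1-\theta^2$ or $\sigma=1$, and recall that $N\ge\rho^{20}$. With probability at least $1-C\rho^{-6}$ the configuration at time $t$ is then $(\rho^{-\alpha},\rho)$-flat at a point $a$ with $|a|\le\Lambda$, and $X_1\ge a-D$, where $D=\rho^{1-\alpha/3}$.

For $y\le2\ell$ flatness gives $|F(a+y)-y_+^2|\le\rho^{2-\alpha}e^{2\ell/\rho}\le D^2/2$. Let $k\le n_\rho$. Then $F(a+\sqrt k+D)\ge k$, and $F(a+\sqrt k-D)<k$ if $\sqrt k\ge D$. If $\sqrt k<D$ we use $X_k\ge a-D$. In all cases $|X_k-a-\sqrt k|\le2D\le\rho^{1-\gamma}$. The other particles are to the right of $X_{n_\rho}\ge a+\frac34\ell$.
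\end{proof}

\subsection{Localization}\label{s52}

In the rest of the section the constants, and the meaning of ``$\rho$ large'', may depend on $k$ and $g$.

\begin{lemma}\label{local}
Let a system start from a configuration which is $\rho$-good at $a$, with $|a|\le\Lambda$ and $\rho^{10}\le\Lambda$. Then the law of $(X_j(s))_{j\le k+1,\,s\le\rho^2}$ is within $C\rho^{-6}$, in total variation, of the corresponding law for the edge process started from the inner particles.
\end{lemma}

\begin{proof}
Continue the paths of the particles after their removal. Except with negligible probability there are at most $2\rho^2$ rings, and by (H1) the first $\lfloor3\rho^2\rfloor$ inner paths stay to the left of $a+\ell/2$.

Each particle is duplicated at rate $1/N$. We compare with the branching process without removals and use the many-to-one formula. The probability that an outer particle or one of its descendants reaches $a+\ell/2$ is at most
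\[
e^{\rho^2/N}\sum_{j>n_\rho}C_0\exp\Big\{-\frac{(x_j-a)^2}{9C_0\rho^2}\Big\}\le C\rho^2e^{-c\ell^2/\rho^2},
\]
by \eqref{sum}. This is negligible. The probability that some inner particle is duplicated is at most $\rho^2n_\rho/N\le\rho^{-6}$.

Outside these events each ring removes the leftmost inner particle, and the $k+1$ leftmost particles are always inner. They are thus obtained from the inner paths and the clock by the rule of the edge process. The inner paths are independent of each other and of the clock. By (H2), replacing them by Brownian motions costs at most $n_\rho C_0\rho/\Lambda\le C\rho^{-6}$.
\end{proof}

\subsection{Loss of memory}\label{s53}

Here we consider the edge process with $n=\lfloor\rho^3\rfloor$ labelled particles, up to the time $T=\rho^2$. It is constructed from the clock and from the paths $x_i+B_i(t)$, $t\le T$. The initial condition belongs to the cube
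\[
\mathcal B_\rho=\{x\in\R^n:\ |x_i-\sqrt i|\le\rho^{1-\gamma}\text{ for all }i\}.
\]
For such $x$ we have $|F(y)-y_+^2|\le2\rho^{1-\gamma}y_++\rho^{2-2\gamma}+1+(y_+^2-n)_+$. Hence $x$ is $(C_3\rho^{-\gamma},\rho)$-flat at $0$ for a constant $C_3\ge1$, and it is $\rho$-good at $0$.

Let $g$ be as in Theorem \ref{crit}(a), and let $H(x)=E_xg(Z(T))$.

\begin{prop}\label{memory}
$|H(x)-H(x')|\le C\rho^{-\gamma}$ for all $x,x'\in\mathcal B_\rho$.
\end{prop}

Let $\iota(r)$ be the label of the particle of rank $r$ at time $T$. Let $\mathcal N$ be the event that at least $k+1$ particles are alive at time $T$ and that, for some $r\le k$, the paths $\iota(r)$ and $\iota(r+1)$ do not meet in $[0,T]$. Since $\mathcal B_\rho$ is convex and has side $2\rho^{1-\gamma}$, the proposition follows from the next two lemmas.

\begin{lemma}\label{deriv}
$|h\cdot\nabla H(x)|\le C\max_i|h_i|\,P_x(\mathcal N)$ for all $x,h\in\R^n$.
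\end{lemma}

\begin{proof}
Condition on the ring times $0=s_0<s_1<\dots<s_m<T$. We may assume $m\le n-k-1$. Let $H_j$ be the conditional expectation of $g(Z(T))$ as a function of the $n-j$ positions just after $s_j$. It is a symmetric function, and
\[
H_{j-1}(z)=E\,H_j\big(\mathsf r(z+B_{s_j-s_{j-1}})\big),
\]
where $\mathsf r$ deletes the smallest coordinate and $B$ is a Brownian motion in $\R^{n-j+1}$.

Sorting is a Lipschitz map. By backward induction each $H_j$ is therefore the Gaussian convolution of a Lipschitz function, so it is smooth and Lipschitz. Outside ties, which have probability zero, the derivative of $H_j\circ\mathsf r$ vanishes in the deleted coordinate, and in the other coordinates it is that of $H_j$. Differentiating under the expectations we get
\begin{equation}\label{dform}
h\cdot\nabla H_0(x)=\sum_{r=1}^kE\big[\partial_rg(Z(T))\,(h_{\iota(r+1)}-h_{\iota(r)})\big].
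\end{equation}

For $i\ne j$ let $\tau_{ij}$ be the first meeting time of the paths $i$ and $j$, and exchange these two paths after $\tau_{ij}$. This map is an involution, and by the strong Markov property it preserves the law of the paths. If both $i$ and $j$ are alive at time $T$, the same particles are removed before and after the exchange, so $Z(T)$ is unchanged. The map thus sends
\[
\{\iota(r)=i,\ \iota(r+1)=j,\ \tau_{ij}\le T\}\quad\text{onto}\quad\{\iota(r)=j,\ \iota(r+1)=i,\ \tau_{ij}\le T\},
\]
and the contributions of these two events to \eqref{dform} cancel. What is left is supported by $\mathcal N$. We conclude by averaging over the clock.
\end{proof}

\begin{lemma}\label{meet}
$P_x(\mathcal N)\le C\rho^{-1}$ for all $x\in\mathcal B_\rho$.
\end{lemma}

\begin{proof}
Let $\eta=\gamma/20$, $A=\rho^{2\eta}$ and $\kappa=\frac12-\frac\gamma8$.

{\it A curve below the surviving paths.} Let $R_i=\theta_0^i\rho$ and $\delta_i=C_3R_i^{-\gamma}$, and let $I$ be the last index with $R_I\ge\rho^\eta$. We apply Proposition \ref{onestep}, where now $N=\Lambda=\infty$. The following statements hold except with negligible probability.

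By (b), for $i\le I$ the configuration at time $T-R_i^2$ is $(\delta_i,R_i)$-flat at a point $a_i$, with $a_0=0$ and $|a_i-a_I|\le CR_i^{1-\gamma}$. By (a) at the scale $R_I$, $X_{k+1}(T)\le a_I+R_I$. By (c), for all $i\le I$ and all integers $s\in[0,R_i^2/2]$,
\[
X_1(T-s)\ge a_I-CR_i^{1-\gamma/2}\log R_i .
\]
Finally, each path oscillates by at most $\log\rho$ in each of the intervals $[T-s-1,T-s]$, $s\le T/2$ an integer, and by at most $\rho\log\rho$ in $[0,T]$.

For an integer $s\le T/2$ we use the largest admissible $i$. If $i<I$ then $R_i\le C\sqrt s$, and $X_1(T-s)\ge a_I-s^\kappa$. If $i=I$ then $X_1(T-s)\ge a_I-A/2$. Put $p=\lfloor a_I\rfloor$, so that $|p|\le C\rho^{1-\gamma}$. It follows that each of the paths $w$ with labels $\iota(1),\dots,\iota(k+1)$ satisfies
\begin{equation}\label{tube}
w(T)\le p+A,\qquad w(T-s)>p-A-(1+s)^\kappa\quad\text{for all }s\in[0,T/2].
\end{equation}
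Such a path starts to the left of $2\rho\log\rho$, so its label is at most $9\rho^2\log^2\rho$.

{\it The bound for one pair.} Fix an integer $p$ and two labels. Let $\mathcal E$ be the event that both paths satisfy \eqref{tube} and do not meet in $[T/2,T]$. The joint density of the two positions at time $T/2$ is at most $C\rho^{-2}$. Lebesgue measure is reversible for Brownian motion, so reversing time gives
\[
P(\mathcal E)\le C\rho^{-2}\int_{(0,2A+1]^2}P\Big(z+B_s+\big((1+s)^\kappa-1\big)(1,1)\in\mathcal W\ \text{ for all }s\le T/2\Big)dz .
\]
Here $B$ is a planar Brownian motion and $\mathcal W=\{0<z_1<z_2\}$. The other order of the two paths gives a factor $2$.

The drift is square integrable on $(0,\infty)$, because $\kappa<\frac12$. Hence all the moments of the Cameron--Martin density are bounded uniformly in $T$. By H\"older's inequality the integrand is at most $C\,P_z(\zeta>T/2)^{1-\eta}$, where $\zeta$ is the exit time from $\mathcal W$ of Brownian motion without drift.

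The exit time from a wedge of angle $\pi/4$ has finite moments of every order less than $2$, \cite{Sp}. Moreover $P_z(\zeta>t)$ increases when a vector of $\mathcal W$ is added to $z$. By scaling and Markov's inequality we get $P_z(\zeta>T/2)\le C(A/\rho)^{4-\eta}$ in the domain of integration. Therefore
\[
P(\mathcal E)\le C\rho^{-2}A^2(A/\rho)^{4-5\eta}\le C\rho^{-6+17\eta}.
\]
There are at most $C\rho^{1-\gamma}$ values of $p$ and $C\rho^4\log^4\rho$ pairs of labels. Since $17\eta<\gamma$, the sum of these probabilities is at most $C\rho^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}\label{s54}

{\it Construction of $\pi$ and proof of (a).} Let $\mu_\rho(g)$ be the value of $H$ at the center $(\sqrt i)_{i\le n}$ of $\mathcal B_\rho$. Take a system as in (a) and $\rho\le R^{1/10}$. By Proposition \ref{rigid}, with probability at least $1-C\rho^{-6}$ its configuration at time $R^2-\rho^2$ is $\rho$-good at some $a$. In that case
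\[
x=\big(X_1-a,\dots,X_{n_\rho}-a,\sqrt{n_\rho+1},\dots,\sqrt n\,\big)\in\mathcal B_\rho .
\]
Up to a translation, $x$ has the same inner particles as the system. We apply Lemma \ref{local} to both of them, and then Proposition \ref{memory}. This gives
\begin{equation}\label{cauchy}
|Eg(Z(R^2))-\mu_\rho(g)|\le C\rho^{-\gamma}.
\end{equation}

Call \emph{reference process} the edge process started from $(\sqrt i)_{i\ge1}$. It satisfies the assumptions of (a) and (b) for all large $R$. Applying \eqref{cauchy} to it with two values $\rho\le\rho'$, we get $|\mu_\rho(g)-\mu_{\rho'}(g)|\le C\rho^{-\gamma}$. So $\mu_\rho(g)$ has a limit $\mu(g)$. By \eqref{cauchy} with $\rho=R^{1/10}$, the bound in (a) holds with $\mu(g)$ in place of $E_\pi g(Z)$.

By Proposition \ref{rigid} with $\rho=\sqrt j$, the reference process satisfies, for large $j$,
\[
\limsup_{t\to\infty}P\big(|Y_j(t)-\sqrt j|>1+2j^{(1-\gamma)/2}\big)\le Cj^{-3}.
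\]
Hence $Y(t)$ is tight in the product topology. It converges in law to a probability $\pi$ with $E_\pi g(Z)=\mu(g)$. The same bound holds under $\pi$, so $\pi(\cX_0)=1$ by the Borel--Cantelli lemma. The reference process does not involve $C_0$, and neither does $\pi$.

{\it Invariance and proof of (b).} Fix $t>0$. Let $\Gamma$ be a measurable function, bounded by $1$, of a path $[0,S]\to\R^k$. For $m\le\infty$ let $\Gamma_m(x)$ be the expectation of $\Gamma\big((X_j(t+\cdot)-X_1(t))_{j\le k}\big)$ for the edge process started from $x_1,\dots,x_m$. It depends only on the gaps of $x$.

We need two properties of these functions. First, for $m<\infty$ and $0<s<t$,
\[
|\Gamma_m(x)-\Gamma_m(x')|\le2s+C|x-x'|/\sqrt s ,
\]
because with probability $e^{-s}$ the particles move freely up to time $s$. So $\Gamma_m$ is bounded and equicontinuous as $\Gamma$ varies. Second, $\sup_\Gamma|\Gamma_m(x)-\Gamma_\infty(x)|\to0$ as $m\to\infty$, for each $x\in\cX$. Indeed, almost surely only finitely many paths go below any given level before time $t+S$. With the same paths and the same clock, the first $k$ particles of the two processes then coincide up to that time for large $m$.

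Take a sequence as in (b). For large $R$, a $(\delta_0/2,R)$-flat configuration is $(\delta_0,R')$-flat with $R'=\sqrt{R^2-t}$. Fix a large $\rho$ with $\rho^2\ge t+S$. By Proposition \ref{rigid} and Lemma \ref{local},
\[
\sup_\Gamma\Big|E\,\Gamma\big((X_j(R^2+\cdot)-X_1(R^2))_{j\le k}\big)-E\,\Gamma_{n_\rho}(X(R^2-t))\Big|\le C\rho^{-6}+o(1).
\]
By (a) the first $n_\rho-1$ gaps at time $R^2-t$ converge in law to those of $\pi$. By equicontinuity the second expectation tends to $E_\pi\Gamma_{n_\rho}$, uniformly in $\Gamma$. Letting $\rho\to\infty$, we find that the first one tends to $E_\pi\Gamma_\infty$, uniformly in $\Gamma$.

We apply this to the reference process with $S=0$. The law of $Y(R^2)$ converges both to $\pi$ and to the law of $Y(t)$ started from $\pi$. As $t$ is arbitrary, $\pi$ is invariant. Consequently $E_\pi\Gamma_\infty$ is the expectation of $\Gamma((X_j(\cdot))_{j\le k})$ for the edge process started from $\pi$, and (b) follows. \qed

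\section{Proof of Theorem \ref{teo1}}\label{sec6}

Let $x\in\cX$. For every $\eta>0$ its counting function satisfies $|F(y)-y_+^2|\le\eta y_+^2+C(\eta,x)$. Hence $x$ is $(\delta_0/2,R)$-flat at $0$ for all large $R$, and (a) follows from Theorem \ref{crit}(b). We know that $\pi$ is invariant. Uniqueness follows by integrating (a) with respect to any invariant probability on $\cX_0$.

For (c) we start the edge process from $\Pi$, which is almost surely in $\cX$, and show that $EZ_1(t)$ is not constant. Since $Z_j=\int\mathbf 1_{F(y)=j}\,dy$,
\[
EZ_1(0)=\int_0^\infty y^2e^{-y^2}dy=\frac{\sqrt\pi}4,\qquad EZ_2(0)=\int_0^\infty\frac{y^4}2e^{-y^2}dy=\frac{3\sqrt\pi}{16}.
\]
If there is no ring in $[0,t]$, then $F(y,t)$ is Poisson with mean $G_t\Phi(y)$. The ratio $(G_t\Phi-\Phi)/t$ takes values in $[0,1]$ and tends to $\mathbf 1_{y>0}$ for $y\neq0$ as $t\to0$. For $y<0$ and $t\le1$ it is at most $G_1\Phi(y)$. By dominated convergence
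\[
E[Z_1(t)\mid\text{no ring}]=\frac{\sqrt\pi}4+t\int_0^\infty(1-y^2)e^{-y^2}dy+o(t)=(1+t)\frac{\sqrt\pi}4+o(t).
\]
Conditionally on exactly one ring, $Z_1(t)$ converges in law to $Z_2(0)$ as $t\to0$. The two events have probabilities $e^{-t}$ and $te^{-t}$. By Fatou's lemma
\[
EZ_1(t)\ge\frac{\sqrt\pi}4+\frac{3\sqrt\pi}{16}\,t+o(t).
\]
So $\Pi$ seen from its leftmost point is not invariant. \qed

\begin{remark}
The measure $\pi$ can still be approximated with Poisson samples. Take a Poisson configuration with continuous cumulative intensity $h$, where $h(-\infty)=0$ and $h(+\infty)=\infty$. Free motion for a time $s$ changes $h$ into $G_sh$. Given the leftmost point $X_1$, the other points are Poisson with cumulative intensity $(h-h(X_1))_+$, and $h(X_1)$ is exponential with mean one. So the edge process started from $\Pi$ is, at each time, a Poisson sample of a barrier whose time steps and cuts are independent exponential variables. By Theorem \ref{teo1}(a), this sample seen from its leftmost point converges to $\pi$.
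\end{remark}

\section{Proof of Theorem \ref{teo2}}\label{sec7}

We have to check the assumption of Theorem \ref{crit}(b) at a small macroscopic scale. We first state the laws of large numbers that we use. Let $V^N(x,t)$ be the fraction of particles with score at most $x$ at time $t$.

{\bf The stationary case.} For the $N$-BBM seen from its leftmost particle, the empirical measure converges in probability to $2xe^{-\sqrt2x}\mathbf 1_{x>0}\,dx$, \cite[Theorem 1.2]{BT}. We set $L=0$ in this case.

For the bees it converges to the probability density $\psi$ which is positive and solves $-\frac12\Delta\psi=\psi$ in a centered ball, and vanishes on its boundary, \cite[Theorem 1.4]{BBNP}. We let $-L$ be the radius of the ball. By the divergence theorem the integral of $|\nabla\psi|$ over the boundary is $2$.

In both cases $V^N$ converges uniformly, in probability, to a continuous distribution function $V$. It vanishes on $(-\infty,L]$ and satisfies $V(L+x)\sim x^2$ as $x\downarrow0$. Hence $V(L+x)\le Cx^2$, and $\|r^{-2}V(L+r\,\cdot)-\Phi\|\to0$ as $r\to0$.

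{\bf The time dependent case.} In cases (i) and (ii), for each $t>0$, $V^N(\cdot,t)$ converges uniformly, in probability, to a continuous distribution function $V(\cdot,t)$. Let $\mathcal I=\R$ and $b=0$ for the $N$-BBM, and let $\mathcal I=(-\infty,0)$ and $b(x)=(d-1)/(2x)$ for the bees. The functions $V$ and $V_x$ are continuous on $\mathcal I\times(0,\infty)$, and there is a continuous curve $L_t\in\mathcal I$ such that, for $x\in\mathcal I$,
\begin{equation}\label{fbp}
V=V_x=0\ \text{ for }x\le L_t,\qquad V_t=\tfrac12V_{xx}-bV_x+V-1\ \text{ for }x>L_t .
\end{equation}
For the $N$-BBM see \cite[Theorems 1 and 2]{DFPS} and \cite[Theorem 1.1 and Corollary 2.2]{BBP}. For the bees see \cite[Theorems 1.1 and 2.1, Section 1.2]{BBNP} and \cite{BBNP1}. By the strong maximum principle $V_x>0$ for $x>L_t$, $x\in\mathcal I$.

The next proposition is proved in Appendix \ref{app}.

\begin{prop}\label{regular}
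For every $t>0$,
\[
\liminf_{r\to0}\,\|r^{-2}V(L_t+r\,\cdot\,,\,t-r^2)-\Phi\|=0 .
\]
\end{prop}

{\bf Conclusion.} Fix $t>0$, and set $L=L_t$ in the time dependent case. We map a score $x$ to $\sqrt N(x-L)$ and multiply times by $N$. The result is a system in the sense of Section \ref{sec3}. For the $N$-BBM, $\xi$ is Brownian motion and $\Lambda=\sqrt N$.

For the bees, $\sqrt N|L|-\xi$ is the modulus of a $d$-dimensional Brownian motion, so (H1) holds. We take $\Lambda=\min\{1,|L|/8\}\sqrt N$. If $z\le4\Lambda$ the modulus starts from at least $4\Lambda$. Until it reaches $2\Lambda$, the process $\xi$ is a Brownian motion with a drift bounded by $C/\Lambda$. By Girsanov's theorem and Pinsker's inequality, the laws of $\xi$ and of Brownian motion, stopped at that level, are within $C\sqrt s/\Lambda$ on $[0,s]$. The probability of stopping is at most $Ce^{-c\Lambda^2/s}\le C\sqrt s/\Lambda$. This proves (H2), with $C_0$ depending only on $d$ and $L$.

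This fixes $\delta_0$. We now choose $r\in(0,\sqrt t)$, independent of $N$, such that $R:=r\sqrt N\le\delta_0^8\Lambda$ and
\[
\|r^{-2}V(L+r\,\cdot\,,\,t-r^2)-\Phi\|\le\delta_0/4 .
\]
In the stationary case $V$ does not depend on time, and we translate the $N$-BBM so that $x^N_1(t-r^2)=0$.

At the macroscopic time $t-r^2$ we have $R^{-2}F(Ry)=r^{-2}V^N(L+ry,t-r^2)$. By the law of large numbers this configuration is $(\delta_0/2,R)$-flat at $0$ with probability tending to one. The macroscopic time $t$ comes $R^2$ microscopic units later. Theorem \ref{teo2} now follows from the Markov property and Theorem \ref{crit}(b). \qed

\appendix
\section{Proof of Proposition \ref{regular}}\label{app}

We write $L=L_t$ and work in a small closed box centered at $(L,t)$.

{\it The obstacle problem.} Let $\chi_\eta$ be smooth and convex, with $\chi_\eta=0$ near $0$ and $\chi_\eta'=1$ on $[\eta,\infty)$. By \eqref{fbp},
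\[
\big(\partial_t-\tfrac12\partial_x^2+b\,\partial_x\big)\chi_\eta(V)=\chi_\eta'(V)(V-1)-\tfrac12\chi_\eta''(V)V_x^2 .
\]
Since $V_x\ge0$, the integral in $x$ of $\chi_\eta''(V)V_x^2$ is at most $\sup_{\{V\le\eta\}}V_x$. This tends to $0$ with $\eta$, because $V_x$ is continuous and vanishes where $V$ does. Therefore
\begin{equation}\label{obst}
\tfrac12V_{xx}-bV_x+V-V_t=\mathbf 1_{V>0},\qquad V\ge0,
\end{equation}
in the sense of distributions. By parabolic $L^p$ regularity it also holds almost everywhere.

Equation \eqref{obst} is a one-dimensional parabolic obstacle problem with smooth coefficients, and $(L,t)$ is a free boundary point. We use the following results of Blanchet, Dolbeault and Monneau, see \cite[Sections 1--4]{BDM1} and the detailed proofs in \cite{BDM2}. In a smaller box $V_t$, $V_x$ and $V_{xx}$ are bounded. Every sequence $r\to0$ has a subsequence along which
\[
V^r(y,s)=r^{-2}V(L+ry,\,t+r^2s)
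\]
converges locally uniformly. For $s\le0$ the limit is, in our normalization,
\[
y_+^2,\qquad\text{or}\quad(-y)_+^2,\qquad\text{or}\quad ms+(1+m)y^2\ \text{ with }m\in[-1,0].
\]
As $V$ is non decreasing in $x$, the only possible limits are $y_+^2$ and $-s$.

{\it Some limit is $y_+^2$.} Suppose not. Then $V^r(y,-1)\to1$ as $r\to0$, uniformly for $|y|\le3$. Write $\tau$ for the time remaining until $t$. For small $\tau_0$ the region
\[
\mathcal D=\{(x,t-\tau):\ 0<\tau\le\tau_0,\ |x-L|\le3\sqrt\tau\}
\]
is contained in $\{V>0\}$. There $U=V_x$ is positive and solves $U_t=\frac12U_{xx}-(bU)_x+U$.

The function $w=9\tau^{1/4}-(x-L)^2\tau^{-3/4}$ vanishes on the lateral boundary of $\mathcal D$. In $\mathcal D$ it satisfies
\[
w_t-\tfrac12w_{xx}\le-\tau^{-3/4},\qquad|w_x|\le6\tau^{-1/4},\qquad0\le w\le9\tau^{1/4}.
\]
So $w$ is a subsolution of the equation for $U$ if $\tau_0$ is small. By the maximum principle $U\ge cw$ in $\mathcal D$ for some $c>0$. Integrating in $x$ we get $V(L+3\sqrt\tau,t-\tau)\ge c\tau^{3/4}$. This contradicts $V^r(3,-1)\to1$.

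{\it Convergence in the weighted norm.} Take a sequence $r\to0$ along which $V^r(\cdot,-1)\to\Phi$ locally uniformly. For $y\le0$ we have $0\le V^r(y,-1)\le V^r(0,-1)\to0$. For $y\ge0$, the bounds on the derivatives, together with $V(L,t)=V_x(L,t)=0$ and $V\le1$, give $V^r(y,-1)\le C(1+y^2)$ uniformly in small $r$. Since $(1+y^2)/\om(y)\to0$ as $y\to\infty$, we conclude that $\|V^r(\cdot,-1)-\Phi\|\to0$ along this sequence. \qed

\end{document}
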